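\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Energy gap and blow-up for $n$-harmonic maps into the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Consider a closed, connected, oriented Riemannian manifold $(M,g)$ of dimension $n \geq 3$, and denote by $(S^n,g_0)$ the unit sphere in $\R^{n+1}$. The energy
\[E_g(u) = n^{-\frac{n}{2}} \int_M |du|_g^n \, dvol_g\]
of a map $u: M \to S^n$ depends only on the conformal class of $g$. Its critical points are called $n$-harmonic maps. They are the weak solutions of
\begin{equation}
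\label{pde}
\dv_g(|du|_g^{n-2} \, du) + |du|_g^n \, u = 0.
\end{equation}
Homotopy classes of maps $M \to S^n$ are labelled by the degree $d$, and the infimum of $E_g$ in degree $d$ is $|d| \, |S^n|$. This value is attained only by constant maps and conformal diffeomorphisms. In all other cases, minimizing sequences blow up. We study the question whether such a sequence can consist of solutions of (\ref{pde}), or whether there is an energy gap above the infimum.

The corresponding question for surfaces has a long history. J.~Eells and J.C.~Wood \cite{EW} proved that no map of degree one from a torus to $S^2$ is harmonic. For every closed surface of positive genus, a gap in degree one follows from the \L ojasiewicz inequalities of M.~Rupflin \cite{Ru} (see also \cite{MRS}, \cite{RW}).

Less is known for $n \geq 3$. A.~Guerra, X.~Lamy and K.~Zemas \cite{GLZ} proved a sharp stability estimate for maps of degree one between round spheres. D.~Martino, K.~Mazowiecka and R.~Rodiac \cite{MMR} obtained a gap above the M\"obius maps for a free boundary problem on the round ball. In both settings the infimum is attained. For other targets a gap need not exist: G.~Di Matteo and T.~Lamm \cite{DL} found metrics on $S^n \times S^1$ with $n$-harmonic spheres whose energies decrease to the minimum in their class. We are not aware of an earlier answer for maps into the round sphere in any class where the infimum is not attained.

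The question is parallel to R.~Schoen's Compactness Conjecture for the Yamabe equation. M.~Khuri, F.~Marques and R.~Schoen \cite{KMS} deduced that conjecture from the positive mass theorem for $n \leq 24$. Counterexamples are due to S.~Brendle \cite{Br} for $n \geq 52$, and to Brendle and Marques \cite{BM} for $25 \leq n \leq 51$. Recently, J.~Wei and T.~Xu \cite{WX} constructed blow-up for the spinorial Yamabe equation when $n \geq 20$, and excluded it for a class of radial profiles when $n \leq 19$.

We show that the energy gap holds for all manifolds and all degrees if and only if $n \leq 19$.

\begin{theoremA}
Suppose that one of the following conditions holds:
\begin{itemize}
\item[(a)] $3 \leq n \leq 19$
\item[(b)] $(M,g)$ is locally conformally flat
\item[(c)] the Weyl tensor satisfies $|W_g| + |\nabla W_g| > 0$ on $M$.
\end{itemize}
Then for each integer $d$ there is a number $\delta > 0$ such that every $n$-harmonic map $u: M \to S^n$ of degree $d$ with $E_g(u) < |d| \, |S^n| + \delta$ is constant or a conformal diffeomorphism.
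\end{theoremA}

Condition (c) is generic for $n \geq 4$. Thus a generic metric has an energy gap in every dimension.

\begin{theoremB}
For every $n \geq 20$ there are a $C^\infty$ metric $g$ on $S^n$ and smooth diffeomorphisms $u_k: S^n \to S^n$ of degree one such that
\begin{itemize}
\item[(i)] $g$ is not locally conformally flat
\item[(ii)] each $u_k: (S^n,g) \to (S^n,g_0)$ is $n$-harmonic
\item[(iii)] $E_g(u_k) > |S^n|$ for each $k$, and $E_g(u_k) \to |S^n|$
\item[(iv)] $\sup |du_k|_g \to \infty$.
\end{itemize}
The metric $g$ can be taken arbitrarily close to $g_0$ in $C^\infty$.
\end{theoremB}

Both theorems rest on a balancing condition. The difference between the energy density and the Jacobian of an $n$-harmonic map defines a nonnegative measure on $S^n$, whose center of mass is the origin. On a bubble, this measure is described to leading order by a polynomial transverse traceless tensor. For $n \leq 19$, every such tensor moves the center of mass towards the point where the bubble is attached.

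The use of a quadratic form in the Taylor coefficients of the metric goes back to \cite{KMS}. In the proof of Theorem B we use perturbations of the form $f(|x|^2) \, H(x)$, placed at infinitely many scales. This device is taken from \cite{Br} and \cite{BM}, and cubic polynomials $f$ were introduced in \cite{BM}. The transition at dimension $20$ for radial profiles (the case $\ell = 2$ in Section 3) has a counterpart in \cite{WX}.

In Section 2, we derive the balancing condition and list the known results that we need. In Section 3, we determine the sign of the relevant quadratic form. Section 4 contains estimates for bubble scales and necks, and Theorem A is proved in Section 5. In Section 6, we reduce the construction of solutions to a finite-dimensional problem. This problem is governed by an auxiliary function, which we study in Section 7. Theorem B is proved in Section 8.

\section{The balancing condition}

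For a $C^1$ map $u: M \to S^n$ with Jacobian $J_u$, we put
\[e_u = n^{-\frac{n}{2}} |du|^n, \qquad D_u = e_u - J_u, \qquad \cD(u) = \int_M D_u = E_g(u) - \deg(u) \, |S^n|.\]
We define a trace-free symmetric endomorphism $S_u$ by $du^T du = e_u^{2/n} (I + S_u)$, with $S_u = 0$ where $du = 0$. The objects $S_u$, $e_u \, dvol$ and $D_u \, dvol$ are conformally invariant. Since $|J_u| = e_u \sqrt{\det(I+S_u)}$, we have
\begin{equation}
\label{D}
\begin{aligned}
&e_u \, |S_u|^2 \leq C \, D_u &&\text{everywhere,} \\
&D_u = e_u \, \big( \tfrac{1}{4} |S_u|^2 + O(|S_u|^3) \big) &&\text{where } J_u \geq 0.
\end{aligned}
\end{equation}
The first variation of $\cD$ in a direction $\psi$ is $\int \langle P_u,\nabla \psi \rangle$, where
\[P_u = n^{1-\frac{n}{2}} |du|^{n-2} du - \operatorname{cof} du.\]
Note that $du^T P_u = e_u S_u + D_u I$, and that $P_u \, du^T$ is symmetric with trace $nD_u$. If $Y$ is a conformal vector field on $S^n$, then $\nabla Y - \frac{1}{n} (\dv Y) I$ is skew. Therefore
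\begin{equation}
\label{conf}
\langle P_u,\nabla(Y \circ u) \rangle = D_u \, (\dv Y) \circ u.
\end{equation}
The functions $\dv Y$ that occur here are exactly the linear functions on $S^n$.

We write $\cL V = \nabla V + \nabla V^T - \frac{2}{n} (\dv V) I$ for the conformal Killing operator. As an endomorphism, $\cL V$ depends only on the conformal class. We shall use the following known results.

\begin{itemize}
\item[(R)] There are $\epsilon_0, r_0, \gamma_0, C > 0$, depending only on $(M,g)$, with the following property. Every $n$-harmonic map $u: M \to S^n$ is of class $C^{1,\gamma_0}$. If $r \leq r_0$ and $\int_{B_r(x)} e_u \leq \epsilon_0$, then $r \sup |du| + r^{1+\gamma_0} [du]_{\gamma_0} \leq C$ on $B_{r/2}(x)$. (See \cite{MY}, \cite{St}, \cite{DF}, \cite{WW}.)
\item[(L)] A nonconstant $W^{1,n}_{loc}$ map from a connected oriented Riemannian $n$-manifold to $S^n$ with $D_u = 0$ almost everywhere is continuous \cite{GHP}, and hence a smooth conformal local diffeomorphism (\cite{LS}, Theorem 4.4). If the domain is closed, the map is a covering, hence a diffeomorphism. If the domain is an open subset of $\R^n$, it is a M\"obius map by Liouville's theorem.
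\item[(K)] On $\R^n$, the third derivatives of $V$ are constant linear combinations of the second derivatives of $\cL V$. So on a connected open set, $V$ is a polynomial whenever $\cL V$ is. Moreover, let $\Omega$ be a bounded Lipschitz domain and $B \Subset \Omega$ a ball. If $V \in H^1_{loc}(\Omega)$ and $\cL V \in L^2(\Omega)$, then $V \in H^1(\Omega)$. If $V$ is also orthogonal to $\ker \cL$ in $L^2(B)$, then $\|V\|_{H^1(\Omega)} \leq C \, \|\cL V\|_{L^2(\Omega)}$. (See \cite{Re}, Chapter 3, and \cite{Da}.)
\end{itemize}

\begin{proposition}
\label{identities}
Let $u: M \to S^n$ be $n$-harmonic. For every smooth vector field $X$ on $M$, every smooth function $\chi$ on $M$, and every conformal vector field $Y$ on $S^n$,
\begin{gather}
\label{inner}
\int_M e_u \, \langle S_u,\nabla X \rangle = 0, \\
\label{outer}
\int_M \chi \, D_u \, (\dv Y) \circ u + \int_M \langle P_u \nabla \chi, Y \circ u \rangle = 0.
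\end{gather}
In particular,
\begin{equation}
\label{balance}
\int_M D_u \, u = 0.
\end{equation}
\end{proposition}

\textbf{Proof.}
Let $\Phi_t$ be the flow of $X$ and $u_t = u \circ \Phi_t$. A change of variables shows that $E_g(u_t)$ is smooth in $t$, and that its derivative at $t=0$ is the left side of (\ref{inner}). By convexity and (\ref{pde}),
\[E_g(u_t) - E_g(u) \geq n \int_M e_u \, u \cdot (u_t-u) = -\frac{n}{2} \int_M e_u \, |u_t-u|^2 \geq -Ct^2.\]
This gives (\ref{inner}). Since the degree is locally constant, $u$ is a critical point of $\cD$. The variation $\psi = \chi \, Y \circ u$ and (\ref{conf}) give (\ref{outer}), and the choice $\chi = 1$ gives (\ref{balance}). \qed

\section{A quadratic form on polynomial tensors}

We begin with functions of one variable. For an integer $m$, let
\[q_m(\varphi) = \int_{-\infty}^\infty \varphi(t)^2 \, \sech^m t \, \tanh t \, dt.\]
Let $\mathcal{E}_m$ be the set of functions $\sum_j c_j \, e^{jt}$ in which the exponents $j$ are integers of the same parity with $2 \leq j < \frac{m}{2}$. This set is closed under differentiation and is contained in $\mathcal{E}_{m+2}$. Comparing $t$ with $-t$, we see that $q_m(e^{jt}) > 0$ for each such $j$.

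\begin{proposition}
\label{one.variable}
If $m \leq 19$, then $q_m(\varphi) > 0$ for all nonzero $\varphi \in \mathcal{E}_m$. If $m \geq 20$, there is a polynomial $f$ of degree at most $3$ with $q_m(e^{2t} f(e^{2t})) < 0$.
\end{proposition}

\textbf{Proof.}
Fix $\ell \in \{2,3\}$ with $\ell < \frac{m}{2}$, and let $N$ be the largest integer with $\ell + 2N < \frac{m}{2}$. Put $a = \ell + \frac{m}{2} - 1$ and $\omega(s) = s^a (1+s)^{-m-1}$. For $\deg f \leq N$, the substitution $s = e^{2t}$ gives
\[q_m(e^{\ell t} f(e^{2t})) = 2^{m-1} \, b(f,f), \qquad b(f,\tilde{f}) = \int_0^\infty f \, \tilde{f} \, (s-1) \, \omega \, ds.\]
For $0 \leq j \leq N+1$, consider the Rodrigues polynomials
\[R_j = \omega^{-1} \, \frac{d^j}{ds^j} \big[ s^j (1+s)^j \, \omega \big].\]
The expression in brackets behaves at infinity like $s^{a+2j-m-1}$, and this exponent is negative. Hence $R_j$ has degree $j$, and its leading coefficient $\kappa_j$ has sign $(-1)^j$. Integration by parts gives $\int R_j \, f \, \omega = 0$ if $\deg f < j$. For $j \leq N$ let
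\[f_j = \frac{R_j(1) \, R_{j+1} - R_{j+1}(1) \, R_j}{s-1}.\]
Then $b(f_j,f) = 0$ if $\deg f < j$, and
\begin{equation}
\label{diagonal}
b(f_j,f_j) = R_j(1) \, R_{j+1}(1) \, \Big| \frac{\kappa_{j+1}}{\kappa_j} \Big| \int_0^\infty R_j^2 \, \omega.
\end{equation}

To compute $r_j = R_j(1)/j!$, we substitute $s = \frac{1+z}{1-z}$ in Cauchy's formula for the $j$-th derivative. We find that $r_j$ is the coefficient of $z^j$ in
\[(1+z)^{a+j} (1-z)^{m-a-j} = (1+z)^{2(\ell+j-1)} \, (1-z^2)^{\frac{m}{2}-\ell-j+1}.\]
The first values are as follows:
\[\begin{array}{c|ccccc}
 & r_0 & r_1 & 2r_2 & r_3 & 8r_4 \\ \hline
\ell = 2 & 1 & 4 & 36-m & 88-4m & m^2-202m+3600 \\
\ell = 3 & 1 & 6 & 64-m & 170-5m & m^2-290m+7296
\end{array}\]
The polynomial $m^2-202m+3600$ equals $123$ at $m = 19$ and $-40$ at $m = 20$.

If $m \leq 19$, then $N \leq 3$ and all entries of the table are positive. Thus $f_j$ has degree $j$, and $b$ is positive definite by (\ref{diagonal}).

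Now let $m \geq 20$ and $\ell = 2$, so that $N \geq 3$. We have $r_3 r_4 < 0$ for $m = 20, 21$, $r_2 r_3 < 0$ for $23 \leq m \leq 35$, and $r_1 r_2 < 0$ for $m \geq 37$. In these cases (\ref{diagonal}) provides $f$. If $m = 22$ or $m = 36$, then $r_j = 0$ for $j=3$ or $j=2$, respectively. The polynomial $f = \frac{R_j}{s-1} - \tau R_j$ then satisfies $b(f,f) = -2\tau \int R_j^2 \, \omega + O(\tau^2)$, which is negative for small $\tau > 0$. \qed \\

Let $\pi: \R^n \to S^n$ be the inverse stereographic projection and $w$ its Jacobian:
\[\pi(x) = \frac{(2x,|x|^2-1)}{1+|x|^2}, \qquad w(x) = \Big( \frac{2}{1+|x|^2} \Big)^n.\]
We orient $S^n$ so that $\pi$ preserves orientation. From now on, a \emph{tensor} is a field of trace-free symmetric endomorphisms. A tensor $K$ on $\R^n$ corresponds under $\pi$ to a divergence-free tensor on the punctured sphere if and only if $\dv(wK) = 0$, that is,
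\begin{equation}
\label{tt}
(1+|x|^2) \, \dv K = 2n \, Kx.
\end{equation}
Let $\mathcal{P}$ be the space of polynomial tensors of degree less than $\frac{n}{2}$ that satisfy (\ref{tt}). On $\mathcal{P}$ we define
\[Q(K) = \int_{\R^n} |K|^2 \, \frac{|x|^2-1}{|x|^2+1} \, w \, dx.\]

\begin{proposition}
\label{positivity}
Let $K \in \mathcal{P}$ be nonzero. If $n \leq 19$ or $\deg K \leq 3$, then $Q(K) > 0$.
\end{proposition}

\textbf{Proof.}
The even and odd parts of $K$ lie in $\mathcal{P}$ and are $Q$-orthogonal. So we may assume that $K$ is even or odd. By (\ref{tt}), $Kx = (1+|x|^2) \, v$ for a polynomial vector field $v$. Since $K$ is trace-free, $\dv(w \, Kx) = 0$. This means that $(1+|x|^2) \dv v = 2(n-1) \, v \cdot x$. Hence $x \cdot Kx = (1+|x|^2)^2 \, \Phi$ for a polynomial $\Phi$. We have
\begin{equation}
\label{orders}
\begin{aligned}
&\deg v \leq \deg K - 1, &&v = K(0) \, x + O(|x|^2), \\
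&\deg \Phi \leq \deg K - 2, &&\Phi = O(|x|^2).
\end{aligned}
\end{equation}

We pass to the cylinder by writing $x = e^t \theta$ with $\theta \in S^{n-1}$, and we abbreviate $T = \tanh t$. Let $A = \theta \cdot K\theta$, let $\beta$ be the tangential part of $K\theta$, and let $\sigma$ be the trace-free part of the tangential block of $K$. Then $A = 4\cosh^2 t \; \Phi$, $\beta = 2\cosh t \; v^{\rm tan}$, and
\[Q(K) = \int_{\R \times S^{n-1}} \Big( \frac{n}{n-1} \, A^2 + 2|\beta|^2 + |\sigma|^2 \Big) \, T \, \sech^n t.\]
With $d$ and $\dv$ taken on $S^{n-1}$, equation (\ref{tt}) becomes
\begin{equation}
\label{cylinder}
A' - nTA + \dv \beta = 0, \qquad \beta' - nT\beta + \dv \sigma - \frac{1}{n-1} \, dA = 0.
\end{equation}
We expand $(A,\beta,\sigma)$ in scalar, vector and tensor spherical harmonics. The modes are mutually orthogonal on each slice, and each of them satisfies (\ref{cylinder}). It suffices to show that every nonzero mode contributes a positive amount to $Q(K)$.

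The functions $\rho_m = T \sech^m t$ satisfy
\begin{gather*}
\rho_m T^2 = \rho_m - \rho_{m+2}, \qquad (\rho_m T)' = -m\rho_m + (m+2) \rho_{m+2}, \\
\rho_m'' = m^2 \rho_m - (m+1)(m+2) \rho_{m+2}.
\end{gather*}
Put $\partial_p \varphi = \varphi' - pT\varphi$. For $\varphi \in \mathcal{E}_m$, integration by parts yields
\begin{equation}
\label{parts}
q_m(\partial_p \varphi) = q_m(\varphi') + p(p-m) \, q_m(\varphi) + p(m+2-p) \, q_{m+2}(\varphi).
\end{equation}

\emph{Tensor modes.} Here $A = 0$, $\beta = 0$ and $\sigma = \varphi(t) \, \tau$, where $\tau$ is a divergence-free tensor on $S^{n-1}$ of $L^2$-norm one. The terms of degree $0$ and $1$ in $K$ have the form $\cL X$. Their $\sigma$-components lie in the range of the conformal Killing operator of $S^{n-1}$, so they are orthogonal to $\tau$. Hence $\varphi \in \mathcal{E}_n$. The contribution of the mode is $q_n(\varphi)$.

\emph{Vector modes.} Here $A = 0$, $\beta = a(t) \, U$ and $\sigma = b(t) \, (\nabla U + \nabla U^T)$. The field $U$ is divergence-free, has $L^2$-norm one, and satisfies $\dv(\nabla U + \nabla U^T) = -\kappa \, U$. Thus $\int |\nabla U + \nabla U^T|^2 = 2\kappa$, and (\ref{cylinder}) reads $\kappa b = a' - nTa$. If $\kappa = 0$, then $a \sech^n t$ is constant, hence zero, and the mode vanishes. Let $\kappa > 0$. Since $K(0) \, x$ is a gradient, (\ref{orders}) shows that $a = \varphi \cosh t$ with $\varphi \in \mathcal{E}_{n-2}$. Then $\kappa b = \cosh t \; \partial_{n-1} \varphi$. By (\ref{parts}), the contribution is
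\[\frac{2}{\kappa} \, \big[ q_{n-2}(\varphi') + (\kappa+n-1) \, q_{n-2}(\varphi) + (n-1) \, q_n(\varphi) \big].\]

\emph{Scalar modes.} Here $A = a(t) \, Y$, $\beta = b(t) \, dY$ and $\sigma = c(t) \, \mathring{\nabla}^2 Y$, where $\Delta Y = -\lambda Y$, $\int Y^2 = 1$, and $\mathring{\nabla}^2$ is the trace-free Hessian. Put
\[\Lambda = \int |\mathring{\nabla}^2 Y|^2 = \frac{n-2}{n-1} \, \lambda \, (\lambda-n+1).\]
Then (\ref{cylinder}) gives
\[\lambda b = a' - nTa, \qquad \Lambda c = \lambda \, (b' - nTb) - \frac{\lambda}{n-1} \, a.\]
The function $\psi = a \sech^n t$ tends to zero at both ends. It satisfies $\psi' = 0$ if $\lambda = 0$, and $\psi'' = \psi$ if $\lambda = n-1$. In these cases the mode vanishes. In all other cases $\Lambda > 0$. Put $m = n-4$ and $p = n-2$. By (\ref{orders}), $a = \varphi \cosh^2 t$ with $\varphi \in \mathcal{E}_m$. The contribution, multiplied by $\Lambda$, is
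\begin{equation}
\label{scalar}
\frac{n\Lambda}{n-1} \, q_m(\varphi) + \frac{2\Lambda}{\lambda} \, q_m(\partial_p \varphi) + q_m \Big( \partial_p^2 \varphi - \frac{\lambda}{n-1} \, \varphi \Big).
\end{equation}
We insert $\partial_p^2 \varphi = \varphi'' - 2pT\varphi' + (p^2 - p(p+1) \sech^2 t) \, \varphi$ and integrate by parts. Since $p = m+2$, we obtain
\begin{align*}
q_m(\partial_p \varphi) &= q_m(\varphi') + 2p \, q_m(\varphi), \\
q_m(\partial_p^2 \varphi) &= q_m(\varphi'') + 4p \, q_m(\varphi') + 4p^2 \, q_m(\varphi) \\
&\quad + 2p \, q_{m+2}(\varphi') + 2p(p+1) \, q_{m+4}(\varphi), \\
-2 \int \rho_m \, \varphi \, \partial_p^2 \varphi &= 2 \, q_m(\varphi') - (p^2+4) \, q_m(\varphi) + p(p+1) \, q_{m+2}(\varphi).
\end{align*}
Therefore (\ref{scalar}) equals
\begin{align*}
&q_{n-4}(\varphi'') + 2(\lambda+n-2) \, q_{n-4}(\varphi') + \lambda(\lambda+2n-8) \, q_{n-4}(\varphi) \\
&+ (n-2) \, \big[ 2 \, q_{n-2}(\varphi') + \lambda \, q_{n-2}(\varphi) + 2(n-1) \, q_n(\varphi) \big].
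\end{align*}

In all three cases, the contribution of a nonzero mode is a combination, with positive coefficients, of terms $q_m(\tilde{\varphi})$ with $m \leq n$ and $0 \neq \tilde{\varphi} \in \mathcal{E}_m$. For $n \leq 19$ these terms are positive by Proposition \ref{one.variable}. For $\deg K \leq 3$ each $\tilde{\varphi}$ is a multiple of a single exponential, so they are again positive. \qed \\

Call a polynomial tensor \emph{trivial} if it equals $\cL X$ for a polynomial vector field $X$. The next result explains how elements of $\mathcal{P}$ arise.

\begin{proposition}
\label{liouville}
Let $h$ be a polynomial tensor which is zero or has a nontrivial part of top degree. Let $Z \subset \R^n$ be finite and $V \in H^1_{loc}(\R^n \setminus Z)$. Suppose that $K = \cL V - h$ satisfies $\int |K|^2 w < \infty$ and $\dv(wK) = 0$ on $\R^n \setminus Z$. Then $V$ is a polynomial, $K \in \mathcal{P}$, and $\deg K \leq \deg h$. If $h = 0$, then $K = 0$.
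\end{proposition}

\textbf{Proof.}
Suppose first that $h \neq 0$, and let $m = \deg h$. Fix a ball $B$ whose closure does not contain the origin. The integral bound gives $\int_B |K(Rx)|^2 \, dx = o(R^n)$ as $R \to \infty$. If $m \geq \frac{n}{2}$, it follows that $\cL(R^{-m-1} V(R \, \cdot))$ converges in $L^2(B)$ to the top part of $h$. By (K), this part is trivial, contrary to our assumption. Thus $m < \frac{n}{2}$.

Among polynomial vector fields of degree at most $m+1$, let $V_0$ minimize $\int |\cL V_0 - h|^2 w$. Put $K_0 = \cL V_0 - h$. The field $X = (1+|x|^2) \dv K_0 - 2n K_0 x$ has degree at most $m+1$, so
\[0 = \int \langle K_0,\cL X \rangle \, w = -2 \int \frac{|X|^2}{1+|x|^2} \, w.\]
Hence $K_0 \in \mathcal{P}$. If $h = 0$, we take $V_0 = 0$ and $K_0 = 0$.

Now regard $U = V - V_0$ as a vector field on $S^n$ with finitely many points removed. The tensor $\cL U = K - K_0$ is square integrable and divergence-free there. Applying (K) to half-balls in a conformal chart at each puncture, we get $U \in H^1(S^n)$. Smooth fields vanishing near the punctures are dense in $H^1(S^n)$. Thus $\int |\cL U|^2 = 0$. So $K = K_0$, and $V$ is a polynomial by (K). \qed

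\section{Estimates for scales and necks}

The first result of this section will bound the scale of a bubble by a power of $\cD$. Its proof uses a capacity estimate of a kind familiar from the theory of quasiregular maps.

\begin{proposition}
\label{scale}
Suppose that $(M,g)$ is not conformally equivalent to $(S^n,g_0)$. Let $u_k: M \to S^n$ be $C^1$ maps of a fixed degree $d \geq 0$ with $0 < \cD(u_k) \to 0$. Then a subsequence converges almost everywhere to a constant. Moreover, there are $\gamma > 0$ and points $p_k \in S^n$ such that
\[\operatorname{vol} \{\dist(u_k,p_k) \geq 1\} \leq C \, \cD(u_k)^\gamma.\]
\end{proposition}

\textbf{Proof.}
The integrand $D_u$ is nonnegative, has growth of order $n$, and is polyconvex in $du$. Such integrals are weakly lower semicontinuous in $W^{1,n}$ by \cite{AF}. Hence every weak limit $u$ satisfies $D_u = 0$, and is constant by (L). This proves the first statement.

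Put $\tau_k = \cD(u_k)^{1/(2n)}$. Let $B_k \subset S^n$ be a closed ball of least radius whose preimage has at least half the volume of $M$. Denote its center by $p_k$ and its radius by $\sigma_k \in [0,\frac{\pi}{2}]$. We claim that $\sigma_k \leq \tau_k$ for large $k$.

Otherwise, along a subsequence, let $\psi_k$ be the conformal dilation fixing $\pm p_k$ that maps $B_k$ onto a hemisphere. Then $\cD(\psi_k \circ u_k) \leq C \sigma_k^{-n} \cD(u_k) \to 0$. By the first statement, we may assume that $\psi_k \circ u_k$ converges almost everywhere to a constant $a$. The distance from $a$ to $\psi_k(B_k)$ tends to zero. Hence, for small $\eta$, the set $\psi_k^{-1}(B_\eta(a))$ lies in a ball of radius $C\eta\sigma_k < \sigma_k$. The preimage of this ball has almost full volume, which contradicts the choice of $B_k$.

Put $L_k = \log(1/\tau_k)$, $\beta_k = \max\{\dist(\cdot,p_k),\tau_k\}$ and $f_k = \log(\beta_k \circ u_k/\tau_k)$. The function $f_k$ vanishes on at least half of $M$. Writing $e_{u_k} = J_{u_k} + D_{u_k}$ and using the degree formula, we get
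\[\int_M |df_k|^n \leq C \, d \int_{S^n} \beta_k^{-n} + C \, \tau_k^{-n} \, \cD(u_k) \leq C L_k.\]
Trudinger's inequality \cite{Tr} states that $\int_M \exp \big( c \, (|f|/\|df\|_{L^n})^{n/(n-1)} \big) \leq C$ for functions vanishing on half of $M$. It gives $\operatorname{vol} \{f_k \geq L_k\} \leq C e^{-c' L_k}$, which is the desired estimate. \qed \\

The absence of necks for $n$-harmonic maps is known (see \cite{DL}). We include a short proof of the version that we need.

\begin{proposition}
\label{neck}
There are $\epsilon_1 \in (0,\epsilon_0/2)$ and $r_1,\gamma_1 > 0$, depending only on $(M,g)$, with the following property. Let $u: M \to S^n$ be $n$-harmonic, let $0 < \sigma < \rho \leq r_1$, and suppose that $u$ has energy at most $2\epsilon_1$ on $B_\rho(x) \setminus B_\sigma(x)$. Then for $R \geq 100$ the oscillation of $u$ on $B_{\rho/R}(x) \setminus B_{R\sigma}(x)$ is at most $CR^{-\gamma_1}$. The constant $C$ depends only on $(M,g)$ and a bound for $E_g(u)$.
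\end{proposition}

\textbf{Proof.}
We use geodesic polar coordinates $(r,\theta)$ and put $t = \log r$, $t_- = \log \sigma + 1$, $t_+ = \log \rho - 1$. All norms refer to the product metric on $[t_-,t_+] \times S^{n-1}$, which differs from $r^{-2} g$ by $O(e^{2t})$. Let $a(t) = \int_{S^{n-1}} |du|^n$. By (R) and interpolation, $|du|(t,\theta)$ is bounded by a constant times a positive power of the integral of $a$ over $[t-1,t+1] \cap [t_-,t_+]$. If $\epsilon_1$ is small, we therefore have $|u-\bar{u}| \leq \frac{1}{6}$, where $\bar{u}(t)$ is the mean of $u$ over $S^{n-1}$.

We apply (\ref{inner}) to radial cut-offs of $r\partial_r$. Since $\nabla(r\partial_r) = I + O(r^2)$, this gives
\[\int_{S^{n-1}} |du|^{n-2} \, |d_\theta u|^2 = \frac{n-1}{n} \, a(t) + O(e^{2t}).\]
Next, recall that $\langle |A|^{n-2} A - |B|^{n-2} B, A-B \rangle \geq \frac{1}{2} |A|^{n-2} |A-B|^2$. We take $A = du$ and $B = d\bar{u}$. As $\langle B,A-B \rangle$ has mean zero on each slice, we find
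\[\int_{S^{n-1}} |du|^{n-2} \langle du,du-d\bar{u} \rangle \geq \frac{1}{3} \, a(t) - Ce^{2t}.\]
Now test (\ref{pde}) with $\zeta(t) \, (u-\bar{u})$, where $\zeta \geq 0$ is Lipschitz and vanishes at $t_\pm$. The Poincar\'e inequality on $S^{n-1}$ yields
\[\int \zeta \, a \leq C_1 \int |\zeta'| \, a + C \int (\zeta+|\zeta'|) \, e^{2t},\]
with $C_1 = C_1(n) \geq 1$. Let $\gamma = \frac{1}{2C_1}$ and $\zeta = e^{-\gamma|t-t_0|} \min\{1,t-t_-,t_+-t\}$. For $t_-+2 \leq t_0 \leq t_+-2$, we obtain
\[\int_{t_0-1}^{t_0+1} a \leq C e^{-\gamma(t_0-t_-)} + C e^{-\gamma(t_+-t_0)}.\]
So $|du|$ decays exponentially away from both ends, and integration gives the bound on the oscillation. \qed

\section{Proof of Theorem A}

After reversing the orientation if necessary, we may assume that $d \geq 0$. Suppose that the theorem fails. By (L), there are $n$-harmonic maps $u_k$ of degree $d$ with
\[0 < \delta_k := \cD(u_k)^{\frac{1}{2}} \to 0.\]
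We write $e_k, D_k, S_k, P_k$ for the associated quantities. We may assume that $u_k$ converges almost everywhere to a constant. This follows from Proposition \ref{scale}, unless $M$ is conformally round. In that case, we precompose each $u_k$ with a sufficiently strong conformal dilation.

We first choose charts. For each $j$, fix a complement $\mathcal{N}_j$ of the trivial tensors in the space of homogeneous polynomial tensors of degree $j$. Given $N \geq 3$, put $\mathcal{N} = \bigoplus_{j=2}^N \mathcal{N}_j$. Each $p \in M$ has an oriented chart $\Psi_p$, with $\Psi_p(0) = p$ and $d\Psi_p(0)$ isometric, in which $g$ is conformal to
\begin{equation}
\label{normal.form}
I + h_p(x) + \varrho_p(x), \qquad h_p \in \mathcal{N}, \qquad |\varrho_p| + |x| \, |\partial \varrho_p| \leq C |x|^{N+1}.
\end{equation}
Indeed, start from normal coordinates. A substitution $x \mapsto x + X(x)$ and a factor $1+f(x)$, homogeneous of degrees $j+1$ and $j$, change the term of degree $j$ by $\partial X + \partial X^T + fI$. They do not affect the lower terms. We do this for $j = 2,\ldots,N$. The resulting charts and conformal factors satisfy bounds independent of $p$.

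If $g$ is locally conformally flat, we use instead charts with $h_p = \varrho_p = 0$. Otherwise we take $N$ so large that $2\gamma(N+1) > n$, where $\gamma$ comes from Proposition \ref{scale}.

A \emph{frame} is a way of viewing a subsequence of the $u_k$. In the \emph{trivial frame} we view the maps on $M$, and we put $\varepsilon_k = 1$. A \emph{rescaled frame} is given by points $x_k \in M$ and scales $\varepsilon_k \to 0$. In such a frame we pull everything back to $\R^n$ by $x \mapsto \Psi_{x_k}(\varepsilon_k x)$, without changing notation. The map $u_k$ is then $n$-harmonic for
\[g_k = I + h_k + \varrho_{x_k}(\varepsilon_k \, \cdot), \qquad h_k = h_{x_k}(\varepsilon_k \, \cdot) \in \mathcal{N}.\]
In every frame, we choose the subsequence so that locally, as measures,
\[e_k \, dvol \rightharpoonup \mathfrak{e}, \qquad \delta_k^{-2} D_k \, dvol \rightharpoonup \mu, \qquad \delta_k^{-2} D_k \, u_k \, dvol \rightharpoonup \nu.\]
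The measure $\nu$ takes values in $\R^{n+1}$, we have $|\nu| \leq \mu$, and $\mu$ has mass at most one. Let $Z$ be the set of atoms of $\mathfrak{e}$. By (R), each atom has mass at least $\epsilon_0$, so $Z$ is finite. Also by (R), we may assume that $u_k \to u_\infty$ in $C^1_{loc}$ away from $Z$. Thus $\nu = u_\infty \, \mu$ away from $Z$. In the trivial frame $u_\infty$ is constant. In a rescaled frame it is constant or a M\"obius map, by (L).

\begin{proposition}
\label{linearization}
Consider a rescaled frame in which $u_\infty = \phi$ is a M\"obius map. After passing to a subsequence, there are M\"obius maps $\phi_k \to \phi$, a tensor $h \in \mathcal{N}$ and a polynomial vector field $V$ with the following properties:
\begin{itemize}
\item[(i)] $\delta_k^{-1} (g_k - I) \to h$ in $C^1_{loc}(\R^n)$.
\item[(ii)] Put $V_k = \phi_k^{-1} \circ u_k - \operatorname{id}$ and $K = \cL V - h$. On $\R^n \setminus Z$, we have $\delta_k^{-1} V_k \to V$ in $H^1_{loc}$ and $\delta_k^{-1} S_k \to K$ in $L^2_{loc}$.
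\item[(iii)] $\nu(\R^n \setminus Z) \cdot \phi(\infty) > 0$ unless $\mu(\R^n \setminus Z) = 0$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
If $g$ is not locally conformally flat, Proposition \ref{scale} implies $\varepsilon_k^n \leq C\delta_k^{2\gamma}$, since $\phi$ covers the sphere. So in all cases $g_k = I + h_k + o(\delta_k)$ in $C^1_{loc}$. Put $\eta_k = \delta_k + \|h_k\|$, for a fixed norm on $\mathcal{N}$.

Fix a ball $B \Subset \R^n \setminus Z$. The Lie algebra of the M\"obius group is $\ker \cL$. By the implicit function theorem, we can choose $\phi_k \to \phi$ so that $V_k$ is orthogonal to $\ker \cL$ in $L^2(B)$. Then $V_k \to 0$ in $C^1_{loc}(\R^n \setminus Z)$. On compact subsets of $\R^n \setminus Z$, the definition of $S_k$ and (\ref{D}) give
\begin{equation}
\label{expansion}
S_k = \cL V_k - h_k + o(1) \, (|dV_k| + \eta_k), \qquad D_k = \big( \tfrac{1}{4} J_\phi + o(1) \big) \, |S_k|^2.
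\end{equation}
Hence $S_k = O(\delta_k)$ in $L^2_{loc}$. By (K), $V_k = O(\eta_k)$ in $H^1_{loc}$.

Suppose that $\delta_k/\eta_k \to 0$ along a subsequence. Divide the first relation in (\ref{expansion}) by $\eta_k$ and take a weak limit. We find an element of $\mathcal{N}$ of norm one that lies in the range of $\cL$ on $\R^n \setminus Z$. By (K) it is trivial, which is impossible. Thus $\eta_k \leq C\delta_k$. After passing to a subsequence, (i) holds, and (ii) holds in the weak sense for some $V \in H^1_{loc}(\R^n \setminus Z)$.

For vector fields $X$ supported in a fixed compact subset of $\R^n \setminus Z$, the relations (\ref{inner}) and (\ref{expansion}) give
\[\int J_\phi \, \langle \delta_k^{-1} \cL V_k - h, \cL X \rangle = o(1) \, \|X\|_{H^1}.\]
In the limit, $\dv(J_\phi K) = 0$ on $\R^n \setminus Z$. Put $U_k = \delta_k^{-1} V_k - V$. Subtract the limit equation and take $X = \chi^2 U_k$ for a cut-off function $\chi$. Since $U_k \to 0$ in $L^2_{loc}$, we obtain $\cL(\chi U_k) \to 0$ in $L^2$. So the convergence in (ii) is strong, and
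\[\mu = \tfrac{1}{4} \, |K|^2 \, J_\phi \, dx \quad \text{on } \R^n \setminus Z.\]

After a translation and a dilation of $\R^n$ and a rotation of $S^n$, we have $\phi = \pi$. These operations multiply the top part of $h$ by a positive constant. By Proposition \ref{liouville}, $V$ is a polynomial, and in the new coordinates $K \in \mathcal{P}$. Moreover,
\[\nu(\R^n \setminus Z) \cdot \phi(\infty) = \tfrac{1}{4} \, Q(K).\]
In case (a), statement (iii) now follows from Proposition \ref{positivity}. In case (b) we have $h = 0$, so $K = 0$. In case (c), the sum of the terms of degree $2$ and $3$ in (\ref{normal.form}) has norm bounded below independently of $p$. Hence $\varepsilon_k^3 \leq C \|h_k\| \leq C\delta_k$. This forces $\deg K \leq \deg h \leq 3$, and Proposition \ref{positivity} applies again. \qed \\

Further bubbles may be attached to $\phi$ at the points of $Z$. For these we need a local balancing condition.

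\begin{proposition}
\label{local.balance}
In the setting of Proposition \ref{linearization}, we have $\nu(\{z\}) \cdot \phi(z) = 0$ for every $z \in Z$.
\end{proposition}

\textbf{Proof.}
Let $q = \phi(z)$ and $Y(y) = (q \cdot y) \, y - q$. This conformal field vanishes at $q$, and $\dv Y = n \, q \cdot y$. Put
\[\tilde{\phi}_k(x) = \phi_k \big( z + g_k(z)^{\frac{1}{2}} (x-z) \big), \qquad X_k = \tilde{\phi}_k^* Y.\]
The field $X_k$ is conformal for the constant metric $g_k(z)$. It converges smoothly to $\phi^* Y$, which vanishes at $z$.

Let $r$ be small, and let $\chi$ be supported in $B_{2r}(z)$ with $\chi = 1$ on $B_r(z)$ and $|d\chi| \leq C/r$. We combine (\ref{outer}) with (\ref{inner}) for the field $\chi X_k$. Using $e_k S_k = du_k^T P_k - D_k I$, we obtain
\begin{align*}
n \int \chi \, D_k \, u_k \cdot q &= \int \chi \, e_k \langle S_k,\nabla X_k \rangle - \int D_k \, d\chi(X_k) \\
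&\quad - \int \langle P_k \nabla \chi, \, Y \circ u_k - du_k(X_k) \rangle.
\end{align*}
Below, constants are independent of $r$, and $k$ is large depending on $r$.

On $B_{2r}(z)$ we have $|X_k| \leq Cr$, $|\partial X_k| \leq C$, $|g_k - g_k(z)| \leq Cr\delta_k$ and $|\partial g_k| \leq C\delta_k$. So the trace-free part of the Lie derivative of $g_k$ along $X_k$ is $O(r\delta_k)$. By (\ref{D}) and the Cauchy--Schwarz inequality, $\int e_k |S_k| \leq C\delta_k$. Hence the first term on the right is at most $Cr\delta_k^2$ in absolute value.

The other two integrands are supported in $B_{2r}(z) \setminus B_r(z)$. There $du_k$ has a bounded inverse, so $D_k \leq C|S_k|^2$ and $|P_k| \leq C|S_k|$. Writing $u_k = \tilde{\phi}_k \circ (\operatorname{id} + \tilde{V}_k)$, we get
\begin{align*}
|Y \circ u_k - du_k(X_k)| &\leq C \, \big| X_k(x+\tilde{V}_k) - X_k(x) - d\tilde{V}_k(X_k) \big| \\
&\leq C \, (|V_k| + |dV_k| + \delta_k).
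\end{align*}
The limits $V$ and $K$ in Proposition \ref{linearization} are polynomials, so they are bounded near $z$. Therefore these two terms are at most $Cr^{n-1} \delta_k^2$. Dividing by $\delta_k^2$ and letting $k \to \infty$, we find $|\int \chi \, q \cdot d\nu| \leq Cr$. Now let $r \to 0$. \qed \\

The last step is an induction on the concentrated energy, as in the usual construction of bubble trees (cf. \cite{Pa}).

\begin{proposition}
\label{induction}
In every frame and at every point $z$, we have $\nu(\{z\}) \cdot u_\infty(z) \geq 0$. The inequality is strict if $\mu(\{z\}) > 0$.
\end{proposition}

\textbf{Proof.}
We argue by induction on the least integer $j$ with $\mathfrak{e}(\{z\}) \leq j\epsilon_1$. If $z \notin Z$, then $\nu(\{z\}) = \mu(\{z\}) \, u_\infty(z)$, and there is nothing to prove. Let $z \in Z$, and put $m = \mathfrak{e}(\{z\})$ and $q = u_\infty(z)$. Let $z_k \in M$ be the point that corresponds to $z$. Choose $r \leq r_1$ with $\mathfrak{e}(\bar{B}_{3r}(z)) < m + \epsilon_1$.

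Consider geodesic balls in $M$ with center in $\bar{B}_{r\varepsilon_k}(z_k)$ on which $u_k$ has energy at least $m - \epsilon_1$. Let $B_{\varepsilon_k'}(x_k')$ be one of least radius. Since $z$ is the only atom of $\mathfrak{e}$ in $\bar{B}_{3r}(z)$, both $\varepsilon_k'$ and $\dist(x_k',z_k)$ are $o(\varepsilon_k)$. The pair $(x_k',\varepsilon_k')$ defines a rescaled frame, whose limit objects we mark with primes. By minimality of $\varepsilon_k'$, every atom of $\mathfrak{e}'$ has mass at most $m - \epsilon_1$. So the induction hypothesis applies at all points of the new frame.

For large $k$, the energy on $B_{r\varepsilon_k}(x_k') \setminus B_{\varepsilon_k'}(x_k')$ is at most $2\epsilon_1$. Let $A_{k,R} = B_{r\varepsilon_k/R}(x_k') \setminus B_{R\varepsilon_k'}(x_k')$. By Proposition \ref{neck} and the continuity of $u_\infty$,
\[\lim_{R \to \infty} \, \limsup_{k \to \infty} \, \sup_{A_{k,R}} |u_k - q| = 0.\]
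It follows that $u_\infty'(\infty) = q$. It also follows that
\[\mu(\{z\}) = \mu'(\R^n) + s, \qquad \nu(\{z\}) \cdot q = \nu'(\R^n) \cdot q + s,\]
where $s \geq 0$ is the limiting mass of $\delta_k^{-2} D_k \, dvol$ on $A_{k,R}$. It remains to show that $\nu'(\R^n) \cdot q \geq 0$, with strict inequality if $\mu' \neq 0$.

If $u_\infty'$ is constant, it equals $q$. Then
\[\nu'(\R^n) \cdot q = \mu'(\R^n \setminus Z') + \sum_{z' \in Z'} \nu'(\{z'\}) \cdot q,\]
and the claim follows from the induction hypothesis. If $u_\infty'$ is a M\"obius map, then Proposition \ref{local.balance} and the induction hypothesis give $\mu'(Z') = 0$. In this case the claim follows from Proposition \ref{linearization}(iii). \qed \\

We can now prove Theorem A. In the trivial frame, $u_\infty$ is a constant $p$ and $\mu(M) = 1$. By Proposition \ref{induction},
\[\nu(M) \cdot p = \mu(M \setminus Z) + \sum_{z \in Z} \nu(\{z\}) \cdot p > 0.\]
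On the other hand, $\nu(M) = 0$ by (\ref{balance}). This contradiction proves the theorem.

\section{Reduction to a finite-dimensional problem}

We turn to the construction of blow-up sequences. Equation (\ref{pde}) degenerates where $du = 0$, so we need a norm that controls $du$ pointwise and behaves well under dilations. Let $\mathcal{X}^j$ be the space of sections over $(S^n,g_0)$ whose derivatives up to order $j$ lie in the Lorentz space $L^{n,1}$. The space $\mathcal{X}^1$ embeds in $C^0$ (see \cite{Ste}).

Let $\mathfrak{c}$ be the space of conformal vector fields on $S^n$. The operator $\cL^* \cL$ is elliptic with kernel $\mathfrak{c}$. By the $L^p$ estimates and real interpolation, it is an isomorphism from $\mathcal{X}^2 \cap \mathfrak{c}^\perp$ to $\mathcal{X}^0 \cap \mathfrak{c}^\perp$.

For a tensor $K$ on $S^n$, we put $g_K = g_0(\exp(K) \, \cdot,\cdot)$. This metric has the same volume form as $g_0$. We denote by $K^{TT}$ the $L^2$-projection of $K$ onto the orthogonal complement of the range of $\cL$.

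\begin{proposition}
\label{reduction}
There are constants $\alpha_0, C > 0$, depending only on $n$, such that the following holds. To each smooth tensor $K$ with $\|K\|_{\mathcal{X}^1} \leq \alpha_0$ we can assign a $C^1$ diffeomorphism $u_K: (S^n,g_K) \to (S^n,g_0)$ with $\|u_K - \operatorname{id}\|_{C^1} \leq C\|K\|_{\mathcal{X}^1}$. The assignment is continuous and $O(n+1)$-equivariant. Put $\Theta(K) = \int D_{u_K} \, u_K \in \R^{n+1}$. Then:
\begin{itemize}
\item[(i)] If $\Theta(K) = 0$, then $u_K$ is smooth and $n$-harmonic.
\item[(ii)] Both of the differences
\[\Theta(K) - \frac{1}{4} \int_{S^n} |K^{TT}|^2 \, y \, dy, \qquad \cD(u_K) - \frac{1}{4} \int_{S^n} |K^{TT}|^2\]
are bounded in norm by $C \, \|K\|_{\mathcal{X}^1} \, \|K\|_{L^2}^2$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
For a vector field $V$ on $S^n$, let $u(y) = \frac{y+V(y)}{|y+V(y)|}$. With respect to $g_K$, the density $D_u$ is a smooth function of $(V,\nabla V,K)$ near zero. By (\ref{D}),
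\begin{equation}
\label{lagrangian}
D_u = \tfrac{1}{4} \, |\cL V - K|^2 + O \big( (|V| + |\nabla V| + |K|)^3 \big).
\end{equation}
Let $G(V,K)$ be the $L^2$-gradient of $\cD(u)$ with respect to $V$. It is affine in $(\nabla^2 V,\nabla K)$, with coefficients that depend smoothly on $(V,\nabla V,K)$. Hence $G$ is a $C^1$ map from a neighborhood of zero in $\mathcal{X}^2 \times \mathcal{X}^1$ to $\mathcal{X}^0$. We have $G(0,0) = 0$ and $\partial_V G(0,0) = \frac{1}{2} \cL^* \cL$.

By the implicit function theorem, there is a unique small $V \in \mathcal{X}^2 \cap \mathfrak{c}^\perp$ with $G(V,K) \in \mathfrak{c}$. It depends continuously on $K$, and $\|V\|_{\mathcal{X}^2} \leq C\alpha$, where $\alpha = \|K\|_{\mathcal{X}^1}$. Let $u_K$ be the corresponding map. It is a diffeomorphism if $\alpha_0$ is small, and equivariance follows from uniqueness.

Suppose that $\Theta(K) = 0$, and let $Y = G(V,K) \in \mathfrak{c}$. By (\ref{conf}), the first variation of $\cD$ in the direction $Y \circ u_K$ vanishes. This direction corresponds to a variation $V'$ of $V$ with $|V' - Y| \leq C\alpha \|Y\|_{L^2}$. Thus
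\[0 = \int \langle Y,V' \rangle \geq (1-C\alpha) \, \|Y\|_{L^2}^2.\]
So $Y = 0$, and $u_K$ is $n$-harmonic. It is of class $C^{1,\gamma_0}$ by (R). Since $du_K$ vanishes nowhere, Schauder theory shows that $u_K$ is smooth. This proves (i).

For every $V' \in \mathfrak{c}^\perp$ we have $\int \langle G(V,K),V' \rangle = 0$. By (\ref{lagrangian}) and the bound $|V| + |\nabla V| + |K| \leq C\alpha$, this implies
\[\Big| \int \langle \cL V - K,\cL V' \rangle \Big| \leq C\alpha \, (\|V\|_{H^1} + \|K\|_{L^2}) \, \|V'\|_{H^1}.\]
On $\mathfrak{c}^\perp$ we have $\|V'\|_{H^1} \leq C\|\cL V'\|_{L^2}$. The choice $V' = V$ gives $\|V\|_{H^1} \leq C\|K\|_{L^2}$. Letting $V'$ vary, we then get
\[\|\cL V - K + K^{TT}\|_{L^2} \leq C\alpha \, \|K\|_{L^2}.\]
We insert these bounds into (\ref{lagrangian}) and use $|u_K(y) - y| \leq C\alpha$. This proves (ii). \qed

\section{A local maximum of an auxiliary function}

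From now on, $n \geq 20$. Put $z_1 = x_2 + ix_3$, $z_2 = x_4 + ix_5$, and
\[H = \operatorname{Re} \, (z_1 \, dz_2 - z_2 \, dz_1)^2.\]
We regard $H$ as a symmetric matrix of homogeneous quadratic polynomials on $\R^n$. It is trace-free and divergence-free, and $H(x) \, x = 0$. Its first row vanishes, and it does not depend on $x_1$. It is invariant under the reflection $\iota(x) = (x_1,-x_2,\ldots,-x_n)$.

Let $f$ be the polynomial given by Proposition \ref{one.variable} for $m = n$, and put $\overline{H} = f(|x|^2) \, H$. The degree of $\overline{H}$ is at most $8$, which is less than $\frac{n}{2}$.

We identify $\xi \in \R$ with the point $(\xi,0,\ldots,0)$. For $\varepsilon > 0$, let $\pi_{\xi,\varepsilon}(x) = \pi(\frac{x-\xi}{\varepsilon})$, and let $w_{\xi,\varepsilon}$ be the Jacobian of this map. The gradient of $w_{\xi,\varepsilon} \, f(|x|^2)$ lies in the span of $x$ and the first coordinate axis. Hence $\dv(w_{\xi,\varepsilon} \, \overline{H}) = 0$. The push-forward $\overline{K}_{\xi,\varepsilon}$ of $\overline{H}$ under $\pi_{\xi,\varepsilon}$ is thus square integrable, and divergence-free away from one point. Therefore $\overline{K}_{\xi,\varepsilon}^{TT} = \overline{K}_{\xi,\varepsilon}$. We define
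\[F(\xi,\varepsilon) = \int_{S^n} |\overline{K}_{\xi,\varepsilon}|^2 = \int_{\R^n} |\overline{H}|^2 \, w_{\xi,\varepsilon}.\]
With $y = \pi_{\xi,\varepsilon}(x)$, we have $\varepsilon \, \partial_\xi \log w_{\xi,\varepsilon} = ny_1$ and $\varepsilon \, \partial_\varepsilon \log w_{\xi,\varepsilon} = ny_{n+1}$. So
\begin{equation}
\label{gradient}
\int_{S^n} |\overline{K}_{\xi,\varepsilon}|^2 \, (y_1,y_{n+1}) \, dy = \frac{\varepsilon}{n} \, \nabla F(\xi,\varepsilon).
\end{equation}

\begin{proposition}
\label{rectangle}
There is a rectangle $\mathcal{R} = [-\xi_0,\xi_0] \times [\varepsilon_-,\varepsilon_+]$, with $\varepsilon_- > 0$, such that $\nabla F$ points strictly inward along each side of $\mathcal{R}$.
\end{proposition}

\textbf{Proof.}
The function $F(0,\varepsilon) = \int |\overline{H}(\varepsilon x)|^2 \, w$ is a polynomial in $\varepsilon$. It vanishes at $0$ and is positive for $\varepsilon > 0$. By (\ref{gradient}), its derivative at $\varepsilon = 1$ is a positive multiple of $q_n(e^{2t} f(e^{2t})) < 0$. So its maximum over $[0,1]$ is attained at an interior point $\varepsilon_*$, where the derivative changes sign from positive to negative.

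We have $\varepsilon \, \partial_\xi y_1 = y_1^2 - 1 + y_{n+1}$. Therefore
\[\varepsilon^2 \, \partial_\xi^2 F = n \int_{\R^n} |\overline{H}|^2 \, \big[ (n+1) \, y_1^2 - 1 + y_{n+1} \big] \, w_{\xi,\varepsilon}.\]
At $(0,\varepsilon_*)$, the term $y_{n+1}$ integrates to zero by (\ref{gradient}). The polynomial $|H|^2$ is homogeneous of degree $4$ and independent of $x_1$. Integrating it against $x_1^2 \, e^{-|x|^2/2}$ and $|x|^2 \, e^{-|x|^2/2}$, we see that
\[\int_{\partial B_r} |H|^2 \, x_1^2 = \frac{r^2}{n+4} \int_{\partial B_r} |H|^2.\]
So we may replace $y_1^2$ by $\frac{1}{n+4} \, (1-y_{n+1}^2)$. It follows that
\[\varepsilon_*^2 \, \partial_\xi^2 F(0,\varepsilon_*) \leq -\frac{3n}{n+4} \, F(0,\varepsilon_*) < 0.\]

Choose $\varepsilon_\pm$ near $\varepsilon_*$ so that $\partial_\varepsilon F(0,\varepsilon_-) > 0 > \partial_\varepsilon F(0,\varepsilon_+)$ and $\partial_\xi^2 F(0,\cdot) < 0$ on $[\varepsilon_-,\varepsilon_+]$. Since $F$ is even in $\xi$, any sufficiently small $\xi_0$ has the required property. \qed

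\section{Proof of Theorem B}

Let $\chi$ be a smooth function with $\chi = 1$ on $[0,1]$ and $\chi = 0$ on $[2,\infty)$. Put $\lambda_N = 2^{-N}$, $\rho_N = \frac{1}{8N^2}$ and $p_N = \frac{1}{N}$, where $p_N$ is regarded as a point of the $x_1$-axis. Following \cite{Br} and \cite{BM}, we set
\[h(x) = \sum_{N \geq N_0} \chi \Big( \frac{|x-p_N|}{\rho_N} \Big) \, \lambda_N^9 \, \overline{H} \Big( \frac{x-p_N}{\lambda_N} \Big).\]
The terms have disjoint supports. Since $\deg \overline{H} \leq 8$, the $N$-th term has $C^j$-norm at most $C_j N^{2j} 2^{-N}$. So $h$ is smooth, and it tends to zero in $C^\infty$ as $N_0 \to \infty$. For $N_0 \geq 2$ it is supported in the unit ball. It is invariant under $\iota$ and vanishes on the $x_1$-axis. Put $\alpha = \sup (|h| + |\partial h|)$; we may assume that $\alpha \leq 1$.

For $(\xi,\varepsilon) \in \mathcal{R}$ and large $N$, let $K_{N,\xi,\varepsilon}$ be the push-forward of $h$ under $\pi_{p_N+\lambda_N \xi, \, \lambda_N \varepsilon}$. This is a smooth tensor on $S^n$, and it depends smoothly on $(\xi,\varepsilon)$. In what follows, constants do not depend on $N$ or $N_0$.

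\begin{proposition}
\label{tensor.estimates}
For $(\xi,\varepsilon) \in \mathcal{R}$ and large $N$, we have
\[\|K_{N,\xi,\varepsilon}\|_{\mathcal{X}^1} \leq C\alpha, \qquad \|K_{N,\xi,\varepsilon} - \lambda_N^9 \, \overline{K}_{\xi,\varepsilon}\|_{L^2} \leq C \, \Big( \frac{\lambda_N}{\rho_N} \Big)^{\frac{n}{2}}.\]
\end{proposition}

\textbf{Proof.}
Write $K = K_{N,\xi,\varepsilon}$ and $p = p_N + \lambda_N \xi$. Let $\Omega^2 |dx|^2$ be the pull-back of $g_0$ under $\pi_{p,\lambda_N \varepsilon}$. We have $|\partial \log \Omega| \leq 2/|x-p|$. Since $h(p) = 0$, we also have $|h| \leq \alpha \, |x-p|$. Hence
\[|\nabla K| \leq \Omega^{-1} \, (|\partial h| + C \, |\partial \log \Omega| \, |h|) \leq C\alpha \, \Omega^{-1}.\]
On the annulus $2^{-j} < |x-p| \leq 2^{1-j}$, the function $\Omega$ is comparable to a constant $\Omega_j$. The volume of this annulus on the sphere is at most $C \, (2^{-j} \Omega_j)^n$. So the $L^{n,1}$-norm of $\nabla K$ over it is at most $C\alpha \, 2^{-j}$. Summing over $j \geq 0$ and using $|K| \leq \alpha$, we get the first estimate.

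The two tensors in the second estimate agree on $B_{\rho_N}(p_N)$. Outside this ball, their difference is at most $C \, (1+|x-p_N|^8)$, and $\Omega \leq C\lambda_N |x-p_N|^{-2}$. Since $n > 16$, integration gives the second estimate. \qed \\

We now complete the proof of Theorem B. If $N_0$ is large, Proposition \ref{reduction} applies to $K = K_{N,\xi,\varepsilon}$. By the symmetry $\iota$, the components $\Theta_2,\ldots,\Theta_n$ of $\Theta(K)$ vanish. Since $n \geq 20$, we have $(\lambda_N/\rho_N)^{n/2} = o(\lambda_N^9)$. Propositions \ref{reduction} and \ref{tensor.estimates}, together with (\ref{gradient}), give
\begin{align*}
\lambda_N^{-18} \, (\Theta_1(K),\Theta_{n+1}(K)) &= \frac{\varepsilon}{4n} \, \nabla F(\xi,\varepsilon) + O(\alpha) + o(1), \\
\lambda_N^{-18} \, \cD(u_K) &= \frac{1}{4} \, F(\xi,\varepsilon) + O(\alpha) + o(1)
\end{align*}
as $N \to \infty$, uniformly on $\mathcal{R}$.

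By Proposition \ref{rectangle}, we can fix $N_0$ so large that the following holds for all large $N$: the first expression points strictly inward along each side of $\mathcal{R}$, and the second is positive on $\mathcal{R}$. The Poincar\'e--Miranda theorem then yields a point $(\xi_N,\varepsilon_N) \in \mathcal{R}$ such that $K_N = K_{N,\xi_N,\varepsilon_N}$ satisfies $\Theta(K_N) = 0$. By Proposition \ref{reduction}, $u_{K_N}$ is a smooth $n$-harmonic diffeomorphism.

Let $g = g_{\pi_* h}$. This metric is smooth and independent of $N$, and it is close to $g_0$ in $C^\infty$ if $N_0$ is large. The M\"obius transformation
\[\psi_N = \pi_{p_N+\lambda_N \xi_N, \, \lambda_N \varepsilon_N} \circ \pi^{-1}\]
is conformal from $(S^n,g)$ to $(S^n,g_{K_N})$. Hence $u_N = u_{K_N} \circ \psi_N$ is a smooth $n$-harmonic diffeomorphism of degree one from $(S^n,g)$ to $(S^n,g_0)$. It satisfies
\[0 < E_g(u_N) - |S^n| \leq C\lambda_N^{18}, \qquad \sup |du_N|_g \geq c \, \lambda_N^{-1}.\]
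This proves (ii), (iii) and (iv). Finally, case (b) of Theorem A shows that $g$ is not locally conformally flat.

\end{document}
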